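\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fl}{\mathfrak l}\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fq}{\mathfrak q}
\newcommand{\BN}{\mathbb N}\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}
\newcommand{\CE}{\mathcal E}\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}\newcommand{\CI}{\mathcal I}
\newcommand{\mv}{\mathcal{MV}}\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Conv}{Conv}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Lie}{Lie}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem*{claim*}{Claim}
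\theoremstyle{definition}\newtheorem*{question}{Question}
\theoremstyle{remark}\newtheorem*{irem}{Remark}

\begin{document}

\title{\Large\bf Saturation of tensor products away from the walls\\
and Minkowski sums of weight polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the tensor product semigroup of every complex semisimple group
is saturated wherever two of the highest weights lie beyond a fixed distance
from the walls of the dominant chamber. The remaining weights, and the
distances to the other facets of the tensor cone, are arbitrary. In this
range, the inclusion problem for Mirkovi\'c-Vilonen polytopes that computes
tensor product multiplicities is solvable as soon as some dilation of it is.
For simply-laced groups, we also prove asymptotic saturation around each
Parthasarathy-Ranga Rao-Varadarajan component with regular highest weight.
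\end{abstract}

\section{Introduction.}

Kato, Naito and Sagaki \cite{KNS} study a Mirkovi\'c-Vilonen (MV) polytope $P$
through its dilations $N\cdot P$. A suitable dilation is a tensor product of
extremal MV polytopes, and is therefore bounded by a Minkowski sum. Dilation
simplifies the picture because it forgets the weight lattice. This paper
concerns the way back, in the problem for which MV polytopes were introduced:
the decomposition of tensor products.

Let $G$ be a complex, simply-connected, semisimple algebraic group, with
dominant weights $\Lambda_+$, root lattice $Q$ and Weyl group $W$. By
Anderson's rule \cite{A}, the irreducible module $V(\nu)$ occurs in
$V(\lambda)\otimes V(\mu)$ exactly when some MV polytope with prescribed
highest and lowest vertices fits inside
$\Conv(W\lambda)\cap(\nu-\Conv(W\mu))$.

\begin{question}
Assume that $\lambda+\mu-\nu\in Q$, and that such an MV polytope exists for
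$(N\lambda,N\mu,N\nu)$ for some $N\ge1$. Does one exist for
$(\lambda,\mu,\nu)$?
\end{question}

This is the saturation problem. For $s\ge3$, we set
\begin{align*}
\Gamma_s&:=\bigl\{p=(p_1,\dots,p_s)\in\Lambda_+^s \mid
 (V(p_1)\otimes\cdots\otimes V(p_s))^G\ne0\bigr\},\\
\ol\Gamma_s&:=\bigl\{p\in\Lambda_+^s\mid p_1+\cdots+p_s\in Q,\
 Np\in\Gamma_s\text{ for some }N\ge1\bigr\},
\end{align*}
and call the elements of $\ol\Gamma_s\setminus\Gamma_s$ \emph{holes}.
Kapovich and Millson \cite[Conjecture 1.4]{KM1} conjectured for $s=3$ that
(1) a simply-laced group has no holes, and (2) no group has a hole consisting
of regular weights.

Part (1) is the theorem of Knutson and Tao \cite{KT} in type $A$. In type $D$
it was proved in \cite{O}, after the low-rank cases \cite{KKM}, \cite{Ki}.
The holes in types $B_2$ and $G_2$ are determined in \cite{KM1}. For the
other types, the results known to us are of two kinds. The first kind
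dilates the weights: see \cite{KM2}, where the factor for $E_8$ is $3600$,
and \cite{BK}, \cite{Sa}, \cite{HS} for the classical groups. The second kind
translates the tensor cone: by \cite[Theorem 1.2]{KM1}, some translate of the
cone into itself contains no holes. This keeps the scale, but does not reach
the facets given by the Horn-type inequalities.

Our main result needs no dilation and reaches all of these facets. Define the
\emph{depth} of $\lambda\in\Lambda_+$ to be
$d(\lambda):=\min_i\pair{\lambda}{\alpha_i^\vee}$, the minimum being taken
over the simple coroots. Thus $\lambda$ is regular if and only if
$d(\lambda)\ge1$.

\begin{ithm}[$=$ Theorem \ref{thm:main}]\label{ithm1}
For every $G$ and $s\ge3$, there exists a constant $c=c(G,s)$ such that each
$p\in\ol\Gamma_s$ having two components of depth at least $c$ lies in
$\Gamma_s$.
\end{ithm}

So if $\lambda$ and $\mu$ have depth at least $c$, then the Horn-type
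inequalities and the root lattice condition determine \emph{all} the
components of $V(\lambda)\otimes V(\mu)$. Theorem \ref{ithm1} contains
\cite[Theorem 1.2]{KM1}: translate the cone by $(c\rho,c\rho,0)$. The number
two cannot be lowered in types $B$, $C$, $F$ (Proposition \ref{prop:sharp}).

\begin{irem}
Theorem \ref{ithm1} falls short of the conjecture. It proves part (2), with
one regularity assumption removed, outside a bounded neighborhood of the
walls. Our constant $c$ is not explicit, we do not show that $c=1$ suffices,
and we do not settle part (1) in type $E$.
\end{irem}

Theorem \ref{ithm1} rests on an exact description of $\Gamma_s$ far out in a
given direction. Here the Minkowski sum is an exact answer, whereas in
\cite{KNS} it is an upper bound.

\begin{ithm}[see Theorem \ref{thm:local}]\label{ithm2}
Let $f\in\Gamma_s$ have two regular components, and let $p\in\Lambda_+^s$
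satisfy $p_1+\cdots+p_s\in Q$. Then $p+kf\in\Gamma_s$ for some $k\ge0$ if and
only if a certain lattice point $\beta(p)$ lies in the Minkowski sum of a
Weyl polytope of a Levi subgroup and a cone spanned by restricted roots. In
particular, such a $k$ exists for every $p\in\ol\Gamma_s$.
\end{ithm}

With only one regular weight, two Levi subgroups interact, and the last
assertion fails already in type $B_2$. In simply-laced types, we prove that it
survives at the Parthasarathy-Ranga Rao-Varadarajan (PRV) triples.

\begin{ithm}[$=$ Theorem \ref{thm:prv}]\label{ithm3}
Let $G$ be simply-laced. Let $f\in\Lambda_+^3$ be such that $f_1$ is regular
and $w_1f_1+w_2f_2+w_3f_3=0$ for some $w_1,w_2,w_3\in W$. Then, for each
$p\in\ol\Gamma_3$, there exists $k\ge0$ such that $p+kf\in\Gamma_3$.
\end{ithm}

Several ingredients come from earlier work. The description of a moment cone
near a point by means of a slice is due to Sjamaar \cite{Sj}, and the relation
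between regular faces and Levi subgroups is developed in \cite{R}. The last
step in the proof of Theorem \ref{ithm2} adapts the dominance argument for the
weights of parabolic Verma modules (cf.\ \cite{Kh}). The passage from Theorem
\ref{ithm2} to Theorem \ref{ithm1} reflects the fact that the holes of an
affine semigroup are grouped along its faces \cite{Kat}. Bernstein had
observed that no further congruence conditions occur for regular triples
\cite[Remark 1.5]{KM1}. What we add is the determination of the weights of the
slice \emph{as generators of a semigroup}, and a saturation theorem for
Minkowski sums (Proposition \ref{prop:mink}).

This paper is organized as follows. In \S2, we fix notation and recall some
facts on tensor products. In \S3, we deduce Theorem \ref{ithm1} from Theorem
\ref{ithm2}, and give applications and examples. In \S4, we prove Theorems
\ref{ithm2} and \ref{ithm3}. The Appendix contains a consequence of Luna's
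slice theorem.

\section{Mirkovi\'c-Vilonen polytopes and tensor products.}

\subsection{Basic notation.}

We write $\BN=\BZ_{\ge0}$. Fix a maximal torus and a Borel subgroup
$T\subset B\subset G$. Let $\Phi$ be the root system, $\alpha_i$ $(i\in I)$
the simple roots, $e_i,f_i\in\Fg=\Lie G$ the Chevalley generators, $\omega_i$
the fundamental weights, and $\rho=\sum_i\omega_i$. (The letter $f$ also
denotes a tuple of weights; the meaning is always clear from the context.)
The highest weight of $V(\lambda)^*$ is denoted by $\lambda^*$; it has the
same depth as $\lambda$. The set of weights of a module $E$ is denoted by
$\wt E$. Our $G$ plays the role of the Langlands dual of the group called $G$
in \cite{KNS}.

We use the following standard fact repeatedly. The weights of an irreducible
module of a semisimple Lie algebra are the points of its weight polytope that
are congruent to the highest weight modulo the root lattice. In particular,
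every dominant weight below the highest weight is a weight.

\subsection{Tensor product multiplicities.}

Let $\mv(\lambda)$ be the set of MV polytopes with highest vertex $\lambda$
contained in $\Conv(W\lambda)$. The $N$-multiple map $P\mapsto N\cdot P$ sends
$\mv(\lambda)$ into $\mv(N\lambda)$ \cite[\S3.1]{KNS}. Let
$\mv(\lambda,\mu;\nu)$ be the set of $P\in\mv(\lambda)$ with lowest vertex
$\nu-\mu$ such that $P\subset\nu-\Conv(W\mu)$. The multiplicity of $V(\nu)$ in
$V(\lambda)\otimes V(\mu)$ is given by either of the following expressions
(\cite{A} and \cite{PRV}, respectively):
\begin{equation}\label{eq:mult}
\#\mv(\lambda,\mu;\nu)=\dim\bigl\{v\in V(\mu)_{\nu-\lambda}\mid
e_i^{\pair{\lambda}{\alpha_i^\vee}+1}v=0\text{ for all }i\in I\bigr\}.
\end{equation}

\begin{lem}\label{lem:levi}
Let $D\subset I$. If $\lambda+\mu-\nu\in\sum_{i\in D}\BZ\alpha_i$, then the
multiplicity \eqref{eq:mult} equals the corresponding multiplicity for the
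Levi subgroup of type $D$.
\end{lem}

\begin{proof}
The weight space in \eqref{eq:mult} lies in the irreducible Levi submodule
generated by the highest weight vector, and is killed by $e_i$ for
$i\notin D$.
\end{proof}

The set $\Gamma_s$ consists of the degrees occurring in the ring of
$G$-invariant functions on the $s$-th power of the base affine space. This
ring is a finitely generated domain, so $\Gamma_s$ is a finitely generated
semigroup. Fix generators $g_1,\dots,g_t$.

\begin{lem}\label{lem:finite}
There is a finite subset $F\subset\ol\Gamma_s$ such that
$\ol\Gamma_s=F+\Gamma_s$.
\end{lem}

\begin{proof}
Write $p\in\ol\Gamma_s$ as $\sum_lc_lg_l$ with rational $c_l\ge0$. Then
$p-\sum_l\lfloor c_l\rfloor g_l$ belongs to $\ol\Gamma_s$, and lies in a
bounded set independent of $p$.
\end{proof}

\section{Saturation away from the walls and its applications.}

\subsection{Main result.}

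\begin{thm}\label{thm:main}
There exists $c=c(G,s)$ such that $p\in\Gamma_s$ whenever $p\in\ol\Gamma_s$
and two of $d(p_1),\dots,d(p_s)$ are at least $c$.
\end{thm}

\begin{proof}
We use Theorem \ref{ithm2}, which is proved in \S\ref{subsec:two}. Suppose
that no such $c$ exists. By symmetry, there are holes $p^{(n)}$, $n\ge1$,
whose first two components have depth at least $n$. By Lemma
\ref{lem:finite}, we can write $p^{(n)}=q^{(n)}+\sum_la_{n,l}\,g_l$ with
$q^{(n)}\in F$ and $a_{n,l}\in\BN$. After passing to a subsequence, $q^{(n)}$
is constant, and each sequence $(a_{n,l})_n$ is either constant or tends to
infinity. Let $H$ be the set of indices $l$ of the second kind. Then
\[
p^{(n)}=p+\sum_{l\in H}a_{n,l}\,g_l\qquad\text{with }p\in\ol\Gamma_s
\text{ independent of }n.
\]
Set $f:=\sum_{l\in H}g_l\in\Gamma_s$. For $a=1,2$ and every $i\in I$, the
numbers $\pair{p^{(n)}_a}{\alpha_i^\vee}$ are unbounded. Hence $f_1$ and $f_2$
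are regular. By Theorem \ref{ithm2}, $p+kf\in\Gamma_s$ for some $k$. For large
$n$, we obtain
\[
p^{(n)}=(p+kf)+\sum_{l\in H}(a_{n,l}-k)\,g_l\in\Gamma_s,
\]
a contradiction.
\end{proof}

\subsection{Applications.}

Let $c=c(G,3)\ge1$. The first corollary follows at once from
\eqref{eq:mult}; it answers the Question in the range of Theorem
\ref{thm:main}.

\begin{cor}
Let $\lambda,\mu,\nu\in\Lambda_+$ with $\lambda+\mu-\nu\in Q$, and assume that
$\mv(N\lambda,N\mu;N\nu)\ne\emptyset$ for some $N\ge1$.

{\rm(1)} If two of the three weights have depth at least $c$, then
$\mv(\lambda,\mu;\nu)\ne\emptyset$.

{\rm(2)} If two of them are regular, then $\mv(m\lambda,m\mu;m\nu)\ne\emptyset$
for every integer $m\ge c$.
\end{cor}

Kostant conjectured that $V(\rho)\otimes V(\rho)$ contains $V(\nu)$ for every
dominant $\nu\le2\rho$. This was proved up to a saturation factor in
\cite{CDM}; see \cite{BJ} for multiples of $\rho$. Combining the polytope used
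in \cite{CDM} with Theorem \ref{thm:main}, we get an exact statement in all
types.

\begin{cor}
If $m\ge c$, then $V(m\rho)\otimes V(m\rho)$ contains $V(\nu)$ for every
dominant weight $\nu\le2m\rho$.
\end{cor}

\begin{proof}
Consider the polytope of real dominant $\xi$ with
$2\rho-\xi=\sum_in_i\alpha_i$, $n_i\ge0$. If $n_i=0$, then
$\pair{\xi}{\alpha_i^\vee}\ge2$. So at a vertex, exactly one of $n_i$ and
$\pair{\xi}{\alpha_i^\vee}$ vanishes for each $i$. The vertex is therefore
$2\rho-2\rho_D$, where $2\rho_D$ is the sum of the positive roots of type $D$
for some $D\subset I$. Lemma \ref{lem:levi} shows that $V(2\rho-2\rho_D)$
occurs in $V(\rho)\otimes V(\rho)$, because the Levi module with highest
weight $\rho_D$ is self-dual. By convexity,
$(m\rho,m\rho,\nu^*)\in\ol\Gamma_3$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Sharpness.}

For $\mathfrak{so}_5$, in the usual coordinates, the classical decomposition
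of a product of two modules of harmonic polynomials is
\begin{equation}\label{eq:so5}
V(k,0)\otimes V(l,0)=\bigoplus_{u,v\ge0,\ u+v\le\min(k,l)}V(k+l-2u-v,\,v);
\end{equation}
compare \cite[Theorem 1.3]{KM1}. For $k=l$, the highest weights are the
integer pairs $x\ge y\ge0$ with $x+y$ even and at most $2k$.

\begin{prop}\label{prop:sharp}
Assume that the Dynkin diagram of $G$ has a double edge. For every $t\ge0$,
there is $p\in\ol\Gamma_3$ with $d(p_3)\ge2t$ such that $Np\in\Gamma_3$ if and
only if $N$ is even.
\end{prop}

\begin{proof}
Let $\alpha_a$ (long) and $\alpha_b$ (short) be the ends of the double edge.
Set
\[
\lambda=(2t+1)\omega_a+t\sum_{i\ne a,b}\omega_i,\qquad
\nu=2\lambda-(t+1)\alpha_a-\alpha_b .
\]
On the subalgebra $\mathfrak{so}_5$ of type $\{a,b\}$, these weights restrict
to $(2t+1,0)$ and $(3t+1,t)$, and $d(\nu)\ge2t$. By Lemma \ref{lem:levi} and
\eqref{eq:so5}, the triple $p=(\lambda,\lambda,\nu^*)$ is as required.
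\end{proof}

Thus one deep weight does not suffice in Theorem \ref{thm:main}. The
proposition also disproves \cite[Conjecture 1.4(3)]{KM1} for $F_4$. That
conjecture predicts that if the weight lattice equals $Q$, then $\Gamma_3$ is
a finite union of sets defined by linear inequalities alone. Such a union
contains either all or none of the large multiples of a given triple.

Similarly, Theorem \ref{ithm3} fails for $\mathfrak{so}_5$: by \eqref{eq:so5},
take $f=((2,1),(2,0),(1,0))$ and $p=((1,0),(1,0),(1,0))$.

\section{Polytopal description of the semigroup along a ray.}

\subsection{Invariant sections near a closed orbit.}\label{subsec:orbit}

Let $f\in\Gamma_s$, with $f_1$ regular. For $p\in\Lambda_+^s$, let $\CL(p)$ be
the line bundle on $(G/B)^s$ whose space of sections is
$\bigotimes_aV(p_a)^*$. There are a product $X$ of $s$ partial flag varieties,
a projection $\pi:(G/B)^s\to X$, and an ample line bundle $\CL$ on $X$, such
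that $\CL(f)=\pi^*\CL$. We regard a point of $X$ as a tuple
$x=(Q_1,\dots,Q_s)$ of parabolic subgroups; $Q_a$ is a Borel subgroup if $f_a$
is regular.

The direct image $\CE(p):=\pi_*\CL(p)$ is a $G$-equivariant vector bundle, and
\[
H^0(X,\CE(p)\otimes\CL^k)=\textstyle\bigotimes_aV(p_a+kf_a)^*.
\]
By the Borel-Weil theorem, its fiber at $x$ is $\bigotimes_aE_a(p)$, where
$E_a(p)$ is an irreducible $Q_a$-module on which the unipotent radical acts
trivially. The highest weight of $E_a(mp)$ is $m$ times that of $E_a(p)$. If
$\sum_ap_a\in Q$, then the center $Z(G)$ acts trivially on the fiber.

Choose a nonzero $\sigma\in H^0(X,\CL)^G$, and let $U$ be the smooth
irreducible affine variety $\{\sigma\ne0\}$. Let $x\in U$ be a point whose
orbit is closed in $U$. Denote its stabilizer by $S$, and set
$\CN:=T_xX/T_x(Gx)$. By Matsushima's theorem, $S$ is reductive. Since it lies
in the Borel subgroup $Q_1$, it is contained in a maximal torus, and so is
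diagonalizable. We write its characters additively. Let $\Sigma$ be the set of
nonzero weights of $S$ on $\CN$, and $\BN\Sigma$ the monoid generated by
$\Sigma$.

\begin{lem}\label{lem:crit}
Let $p\in\Lambda_+^s$. Then $p+kf\in\Gamma_s$ for some $k\ge0$ if and only if
some $S$-weight of the fiber $\CE(p)_x$ lies in $\BN\Sigma$.
\end{lem}

\begin{proof}
Write $\CE=\CE(p)$. We have
$H^0(U,\CE)=\bigcup_k\sigma^{-k}H^0(X,\CE\otimes\CL^k)$, so the first
condition says that $H^0(U,\CE)^G\ne0$. Let $\CI$ be the ideal sheaf of $Gx$
in $U$. As $U$ is affine and $G$ is reductive, we have exact sequences
\[
0\to H^0(U,\CI^{n+1}\CE)^G\to H^0(U,\CI^n\CE)^G\to
(\CE_x\otimes\Sym^n\CN^*)^S\to0 .
\]
Also, $\bigcap_nH^0(U,\CI^n\CE)=0$, since $U$ is irreducible and $\CE$ is
locally free. Hence $H^0(U,\CE)^G\ne0$ if and only if
$(\CE_x\otimes\Sym\CN^*)^S\ne0$, which is the second condition.
\end{proof}

For each $a$, choose a Levi subgroup $L_a$ of $Q_a$ containing $S$, and set
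$\Fq_a=\Lie Q_a$, $\Fl_a=\Lie L_a$. A subscript $\chi$ indicates an $S$-weight
space.

\begin{lem}\label{lem:dim}
For each character $\chi\ne0$ of $S$,
\[
\dim\CN_\chi+\dim\CN_{-\chi}=(s-2)\dim\Fg_\chi-\sum_{a=1}^s\dim\Fl_{a,\chi}.
\]
If $f_a$ is regular, then $\Fl_{a,\chi}=0$.
\end{lem}

\begin{proof}
We have $T_xX=\bigoplus_a\Fg/\Fq_a$ and $T_x(Gx)=\Fg/\Lie S$, and $\Lie S$ has
weight zero. The Killing form identifies $(\Fg/\Fq_a)^*$ with the nilradical
of $\Fq_a$. Therefore
\[
\dim(\Fg/\Fq_a)_\chi+\dim(\Fg/\Fq_a)_{-\chi}=\dim\Fg_\chi-\dim\Fl_{a,\chi}.
\]
Sum over $a$, and subtract $\dim\Fg_\chi+\dim\Fg_{-\chi}=2\dim\Fg_\chi$. If
$f_a$ is regular, then $L_a$ is a torus containing $S$.
\end{proof}

\subsection{The case of two regular weights.}\label{subsec:two}

Assume now that both $f_1$ and $f_2$ are regular. By Lemma \ref{lem:luna} in
the Appendix, we can choose $x$ so that
\begin{equation}\label{eq:pointed}
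\text{no nonempty sum of elements of $\Sigma$ (repetitions allowed) is zero.}
\end{equation}
Set $\Fk:=\bigcap_{a\ge3}\Fl_a$, an $S$-stable subalgebra of $\Fg$. By Lemma
\ref{lem:dim}, for $\chi\ne0$,
\begin{equation}\label{eq:pm}
\chi\in\Sigma\cup-\Sigma\quad\Longleftrightarrow\quad\Fg_\chi\not\subset\Fk .
\end{equation}
Let $S^\circ$ be the identity component of $S$, let $M$ be the centralizer of
$S^\circ$ in $G$, and $\Fm=\Lie M$. Then $M$ is a Levi subgroup containing
$S$.

\begin{lem}\label{lem:stab}
No simple ideal of $[\Fm,\Fm]$ is contained in $\Fk$. The group $S$ equals the
center $Z(M)$.
\end{lem}

\begin{proof}
Each $Q_a\cap M$ contains a Borel subgroup of $M$. In particular,
$Z(M)\subset S$, and $Q_1\cap Q_2$ contains a maximal torus $T'$ of $M$. Let
$\Fm_1\subset\Fk$ be a simple ideal of $[\Fm,\Fm]$. Then the nonzero space
$\Fm_1\cap\Lie T'$ lies in every $\Fq_a$, and hence in $\Lie S$. This is
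impossible, since $\Lie S$ is central in $\Fm$.

A nonzero weight $\chi$ of $S$ on $\Fm$ is trivial on $S^\circ$, so it has
finite order. By \eqref{eq:pointed} and \eqref{eq:pm}, $\Fm_\chi\subset\Fk$.
The subalgebra generated by $\bigoplus_{\chi\ne0}\Fm_\chi$ is normalized by
$\Fm_0$, so it is an ideal of $\Fm$. It is contained in both $[\Fm,\Fm]$ and
$\Fk$, and hence is zero. Thus $S$ acts trivially on $\Fm$, that is,
$S\subset Z(M)$.
\end{proof}

By \eqref{eq:pointed}, there is a cocharacter $\tau$ of $S^\circ$ that is
positive on $\Sigma$. We choose it generic, so that its centralizer is $M$.
Moving $x$ in its orbit, we may assume that $\tau$ is a dominant cocharacter
of $T$. Then $M$ is the standard Levi subgroup of some type $K\subset I$. The
characters of $S=Z(M)$ that are trivial on $Z(G)$ form the group
\[
A:=Q\Big/\sum_{i\in K}\BZ\alpha_i .
\]
It is free, with basis the restrictions $\ol\alpha_i$, $i\notin K$. Let $A_+$
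be the monoid generated by this basis. Every weight of $S$ on $\Fg$ lies in
$A_+\cup-A_+$. So \eqref{eq:pm} becomes
\begin{equation}\label{eq:sigma}
\Sigma=\{\chi\in A_+\setminus\{0\}\mid\Fg_\chi\not\subset\Fk\}.
\end{equation}
We set
\[
J:=\{j\in I\setminus K\mid\ol\alpha_j\notin\Sigma\},\qquad
R:=I\setminus(J\cup K).
\]
Let $\Fg_J$ be the subalgebra generated by $e_j,f_j$ for $j\in J$, and $W_J$
its Weyl group.

\begin{lem}\label{lem:J}
{\rm(1)} We have $\Fg_J\subset\Fk$, and no node of $J$ is adjacent to a node
of $K$. Hence $\alpha_j^\vee\in\Lie S$ for $j\in J$, and $W_J$ acts on $S$ and
on $A$.

{\rm(2)} The set $\Sigma$ is stable under $W_J$.

{\rm(3)} For each $i\in R$, there is an $S$-stable irreducible
$\Fg_J$-submodule $F_i\subset\Fg$ with lowest $S$-weight $\ol\alpha_i$, all of
whose $S$-weights lie in $\Sigma$.
\end{lem}

\begin{proof}
(1) Let $j\in J$. By \eqref{eq:pm}, both $\Fg_{\ol\alpha_j}$ and
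$\Fg_{-\ol\alpha_j}$ lie in $\Fk$. In particular, $e_j,f_j\in\Fk$. The
subalgebra generated by these two spaces is normalized by $\Fm$, so it is an
ideal in the Levi subalgebra of type $K\cup\{j\}$. It therefore contains the
simple factor of this Levi subalgebra to which $e_j$ belongs. If $j$ were
adjacent to $K$, this factor would contain a simple ideal of $[\Fm,\Fm]$,
contrary to Lemma \ref{lem:stab}.

(2) The connected subgroup with Lie algebra $\Fg_J$ lies in $L_a$ for all
$a\ge3$, and so normalizes $\Fk$. Hence $W_J$ permutes the characters $\chi$
with $\Fg_\chi\not\subset\Fk$. By (1), a root supported on $J\cup K$ is a root
of $\Fg_J$ or of $\Fm$. So each $\chi\in\Sigma$ has a positive coefficient at
some $i\in R$. This coefficient is preserved by $W_J$, and (2) follows from
\eqref{eq:sigma}.

(3) Take $v\in\Fg_{\ol\alpha_i}\setminus\Fk$. For $j\in J$, we have
$[f_j,v]=0$, because $\ol\alpha_i-\ol\alpha_j\notin A_+\cup-A_+$. So $v$
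generates an irreducible $\Fg_J$-module $F_i$, whose $S$-weights lie in
$\ol\alpha_i+A_+$. The proper submodule $F_i\cap\Fk$ is zero. Now apply
\eqref{eq:sigma}.
\end{proof}

Let $p\in\Lambda_+^s$ with $\sum_ap_a\in Q$. The group $S$ acts on the line
$E_1(p)\otimes E_2(p)$ by a character $\chi_0$. Both $S$ and $\Fg_J$ act on
$E:=\bigotimes_{a\ge3}E_a(p)$. For each $a\ge3$, choose a maximal torus of
$L_a$ containing $S$, and a positive system for $L_a$ on which $\tau\ge0$. Let
$\eta$ be the sum over $a\ge3$ of the highest weights of the $E_a(p)$,
restricted to $S$. Then
\[
\eta\in\wt E\subset\eta-A_+,\qquad W_J\cdot\wt E=\wt E .
\]
We set $\beta=\beta(p):=\chi_0+\eta\in A$. Replacing $p$ by $mp$ multiplies
both $\eta$ and $\beta$ by $m$. Define an affine action of $W_J$ on $A$ by
\[
w*\xi:=w\xi+(\eta-w\eta).
\]

\begin{thm}\label{thm:local}
The following conditions are equivalent.
\begin{itemize}
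\item[\rm(i)] $p+kf\in\Gamma_s$ for some $k\ge0$.
\item[\rm(ii)] $mp+kf\in\Gamma_s$ for some $m\ge1$ and $k\ge0$.
\item[\rm(iii)] $w*\beta\in A_+$ for all $w\in W_J$.
\item[\rm(iv)] $\beta\in\Conv\{\eta-w\eta\mid w\in W_J\}+\BR_{\ge0}\Sigma$.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{lem:crit}, condition (i) says that $\beta$ lies in
\[
\mathcal W(p):=(\eta-\wt E)+\BN\Sigma .
\]
This set is contained in $A_+$, and is stable under the action $*$ by Lemma
\ref{lem:J}(2).

Clearly (i) implies (ii). Assume (ii). Applying the preceding paragraph to
$mp$, we get $m(w*\beta)\in A_+$ for all $w\in W_J$. This gives (iii). The
polyhedron in (iv) is stable under $*$ and lies in $\BR_{\ge0}A_+$, so (iv)
also implies (iii).

Assume (iii). A vector of weight $\eta$ in $E$ generates an irreducible
$\Fg_J$-module $E_J$. It suffices to show that
\begin{equation}\label{eq:goal}
\beta\in(\eta-\wt E_J)+\BN\Sigma,
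\end{equation}
for this implies both (i) and (iv). Conditions (iii) and \eqref{eq:goal} are
invariant under $*$, and $\eta-w*\beta=w(\eta-\beta)$. So we may assume that
$\eta-\beta$ is dominant for $\Fg_J$. Write
$\beta=\sum_{i\in R\cup J}n_i\ol\alpha_i$ with $n_i\in\BN$, and consider
\[
Y:=E_J\otimes\bigotimes_{i\in R}(F_i^*)^{\otimes n_i}.
\]
The product of the highest weight vectors generates an irreducible
$\Fg_J$-submodule of $Y$, with highest weight
$\zeta=\eta-\sum_{i\in R}n_i\ol\alpha_i$. The weight
$\eta-\beta=\zeta-\sum_{j\in J}n_j\ol\alpha_j$ is dominant for $\Fg_J$ and lies
below $\zeta$, so it is a weight of $Y$. By Lemma \ref{lem:J}(3),
$\wt Y\subset\wt E_J-\BN\Sigma$. This proves \eqref{eq:goal}.
\end{proof}

Every $p\in\ol\Gamma_s$ satisfies (ii) with $k=0$. This completes the proofs
of Theorems \ref{ithm2} and \ref{ithm1}.

\subsection{Minkowski sums in simply-laced types.}

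Let $\Phi$ be simply-laced, with all roots of squared length $2$ for the inner
product $(\cdot,\cdot)$. For $a=2,3$, let $\ell_a$ be a real linear form, and
set $\Phi_a:=\Phi\cap\ker\ell_a$. Let $\Omega_a$ be the set of $T$-weights of
an irreducible module of the Levi subgroup with root system $\Phi_a$, and
$\Pi_a:=\Conv\Omega_a$.

\begin{prop}\label{prop:mink}
Assume that $\Phi_2\cap\Phi_3=\emptyset$. Let
$\Sigma\subset\Phi\setminus(\Phi_2\cup\Phi_3)$ contain exactly one of
$\pm\alpha$ for each root $\alpha\notin\Phi_2\cup\Phi_3$. Then
\[
(\Omega_2+\Omega_3+Q)\cap(\Pi_2+\Pi_3-\BR_{\ge0}\Sigma)
=\Omega_2+\Omega_3-\BN\Sigma .
\]
\end{prop}

\begin{proof}
Let $q$ belong to the left-hand side. By a \emph{real solution} we mean an
expression $q=x_2+x_3-\sum_{\gamma\in\Sigma}r_\gamma\gamma$ with $x_a\in\Pi_a$
and $r_\gamma\ge0$.

\medskip\noindent
{\it Step 1: reduction to a pointed cone.}
Let $\Sigma_0$ be the part of $\Sigma$ lying in the largest linear subspace of
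$\BR_{\ge0}\Sigma$. Then $-\Sigma_0\subset\BN\Sigma$. Take a linear form that
vanishes on $\Sigma_0$ and is positive on $\Sigma\setminus\Sigma_0$, and
perturb it generically. Replace each element of $\Sigma_0$ on which the
perturbed form is negative by its negative. We obtain a set
$\Sigma'\subset\BN\Sigma$ of the same kind as $\Sigma$, lying in an open
half-space. If we add $\lceil r_\gamma\rceil\gamma$ to $q$ for each replaced
$\gamma$, the new point has a real solution for $\Sigma'$. So it suffices to
treat the case that $\Sigma$ lies in an open half-space.

\medskip\noindent
{\it Step 2: an integral dual solution.}
Choose a real solution maximizing $\sum_\gamma r_\gamma$. By linear
programming duality, the maximum equals the minimum of
\[
\varphi(y):=\max_{\Pi_2}y+\max_{\Pi_3}y-y(q)
\]
over the linear forms $y$ with $y\ge1$ on $\Sigma$. Fix a closed Weyl chamber
containing a minimizer, and let $\beta_i$ be its simple roots. The elements of
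$\Sigma$ are positive for this chamber, and $\varphi$ is linear on it.

Give the node $i$ the color $a$ if $\beta_i\in\Phi_a$. An uncolored $\beta_i$
lies in $\Sigma$, and so does $\beta_i+\beta_j$ for adjacent nodes of colors
$2$ and $3$. The support of each element of $\Sigma$ is connected and not of a
single color, so it contains an uncolored node or such a pair. Thus, on our
chamber, the constraints on $y_i:=y(\beta_i)$ are
\[
y_i\ge0;\qquad y_i\ge1\ \ (i\text{ uncolored});\qquad
y_i+y_j\ge1\ \ (i,j\text{ adjacent, of colors }2,3).
\]
The graph of these pairs is bipartite, so this system is totally unimodular.
Hence there is a minimizer $y$ with all $y_i\in\BN$. By complementary
slackness, in our real solution $x_a$ maximizes $y$ on $\Pi_a$, and
$r_\gamma=0$ unless $y(\gamma)=1$.

\medskip\noindent
{\it Step 3: an integral solution with possibly forbidden roots.}
Let $\Psi:=\Phi\cap\ker y$. Since $\Psi\cap\Sigma=\emptyset$, each irreducible
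component $C$ of $\Psi$ has a single color. Let $\Omega$ be the set of points
of $\Omega_2+\Omega_3$ at which $y$ is maximal. It is a translate of the set
of weights of an irreducible module for $\Psi$.

Call a node $e$ with $y_e=1$ a \emph{piece}, and let $R_e$ be the set of roots
in $\beta_e+\BZ\Psi$. The sets $R_e$ partition the roots with $y=1$. Each is a
translate of the set of weights of an irreducible minuscule module for $\Psi$.
Write $\gamma_C$ for the orthogonal projection of $\gamma$ to the span of $C$.
Then $R_e$ is, up to translation, the direct product of its projections
$R_{e,C}$, and $R_{e,C}=\{0\}$ unless $e$ is adjacent to $C$.

The number $n_e:=\sum_{\gamma\in R_e}r_\gamma$ is the coefficient of $\beta_e$
in $\omega-q\in Q$, for any $\omega\in\Omega$. So it is an integer. The point
$q$ lies in $\Conv\Omega-\sum_en_e\Conv R_e$, and in the coset
$\omega-\sum_en_e\beta_e+\BZ\Psi$. This Minkowski sum is a translate of the
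weight polytope of the Cartan component of the corresponding tensor product.
Hence $q$ has a \emph{presentation}
\[
q=u-\gamma_1-\cdots-\gamma_n,\qquad u\in\Omega,
\]
in which exactly $n_e$ of the terms $\gamma_t$ lie in $R_e$, for each $e$. Call
a presentation \emph{minimal} if it minimizes
\[
\#\{t\mid\ell_2(\gamma_t)=0\}+\#\{t\mid\ell_3(\gamma_t)=0\}.
\]
We show that this minimum is zero; then all $\gamma_t$ lie in $\Sigma$, and we
are done. By symmetry, it suffices to exclude \emph{bad} terms, meaning those
with $\ell_2=0$. From now on, $C$ always denotes a component of color $3$.
For $\delta\in C$, we have $\ell_2(\delta)\ne0$ and $\ell_3(\delta)=0$.

\medskip\noindent
{\it Step 4: exchanges.}

\begin{claim*}
Let $\gamma\in R_e$ be a bad term of a minimal presentation, and set
$z_\gamma:=\sum_C(\cdot,\gamma_C)$.

{\rm(a)} For each $C$, the point $u$ minimizes $(\cdot,\gamma_C)$ on $\Omega$.

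{\rm(b)} Let $\gamma'\in R_{e'}$ be another term, which does not maximize
$(\cdot,\gamma_C)$ on $R_{e'}$. Then there is $\delta\in C$ such that replacing
$(\gamma,\gamma')$ by $(\gamma-\delta,\gamma'+\delta)$ gives a minimal
presentation, $\gamma'+\delta$ is bad, $(\gamma,\delta)=1$, and
$\gamma'_C+\delta=\gamma_C$.

{\rm(c)} All terms lying in $R_e$ satisfy $z_\gamma\ge z_\gamma(\gamma)-1$.
All roots in $R_e$ that are not bad satisfy $z_\gamma\le z_\gamma(\gamma)-1$.
\end{claim*}

\noindent{\it Proof of Claim.}
If $\delta\in C$ and $(\gamma,\delta)=1$, then $\gamma-\delta\in R_e$ is not
bad. If (a) fails, there is such a $\delta$ with $u-\delta\in\Omega$. Replacing
$(u,\gamma)$ by $(u-\delta,\gamma-\delta)$ contradicts minimality.

In (b), there is $\delta\in C$ with $(\gamma,\delta)=1$ and
$(\gamma',\delta)=-1$. For every such $\delta$, minimality forces
$\gamma'+\delta$ to be bad, and the new presentation is then minimal. Let
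$\delta'\in C$ satisfy $(\delta,\delta')=1$. Then $\delta'$ cannot have the
same two properties as $\delta$; otherwise $\ell_2$ would vanish on the root
$\delta-\delta'$ of $C$. The same applies to $\delta-\delta'$ in place of
$\delta'$. On the pair $\{\delta',\delta-\delta'\}$, the form
$(\gamma,\cdot)$ takes the values $0,1$, and $(\gamma',\cdot)$ takes the values
$0,-1$. It follows that
\[
(\gamma,\delta')=1+(\gamma',\delta')=(\gamma'+\delta,\delta').
\]
The outer two expressions also agree for $\delta'=\delta$. As $C$ is
irreducible, $\delta$ and these $\delta'$ span the same space as $C$. This
proves (b).

For (c), note that $\gamma_C$ is the unique maximizer of $(\cdot,\gamma_C)$ on
$R_{e,C}$, and that this form has integral differences there. A root of $R_e$
that is not bad differs from $\gamma$ in some component of color $3$; this
gives the second assertion. Let a term $\gamma'\in R_e$ differ from $\gamma$ in
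exactly $k\ge1$ such components. By (b), each of these differences is a root
$\delta_C$ with $\ell_2(\delta_C)=-\ell_2(\gamma')\ne0$. Hence
$0=\ell_2(\gamma)=(1-k)\ell_2(\gamma')$. So $k=1$, and
$z_\gamma(\gamma')=z_\gamma(\gamma)-1$. This proves the claim.

\medskip\noindent
{\it Step 5: a separating form.}
Suppose that a minimal presentation $\mathcal P$ has a bad term
$\gamma\in R_e$. The pieces and the components of color $3$, joined when they
are adjacent in the Dynkin diagram, form a forest. Root the tree containing $e$
at $e$. We \emph{mark} certain pieces $e'$. To each marked $e'$ we attach a
minimal presentation $\mathcal P_{e'}$ and a bad term
$\widehat\gamma_{e'}\in R_{e'}$ of it. The presentation $\mathcal P_{e'}$ will
differ from $\mathcal P$ only in terms belonging to pieces on the path from $e$
to $e'$.

First mark $e$, with $\mathcal P_e=\mathcal P$ and $\widehat\gamma_e=\gamma$.
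Suppose that $e'$ is marked. For each child $C$ of $e'$, set
$z_C:=(\widehat\gamma_{e'})_C$. Let $e''$ be a child of $C$; the terms in
$R_{e''}$ are the same for $\mathcal P_{e'}$ and $\mathcal P$. If one of them,
say $\gamma''$, fails to maximize $(\cdot,z_C)$ on $R_{e''}$, we mark $e''$. We
then define $\mathcal P_{e''}$ and $\widehat\gamma_{e''}=\gamma''+\delta$ by
applying (b) to $\mathcal P_{e'}$. Note that $(\widehat\gamma_{e''})_C=z_C$.

When the process ends, set $z_C:=0$ for all the remaining $C$, and
$z:=\sum_C(\cdot,z_C)$. For a marked piece $e'$, the form $z$ agrees with
$z_{\widehat\gamma_{e'}}$ on $R_{e'}$. Put
\[
b_{e'}:=z(\widehat\gamma_{e'})-1\quad(e'\text{ marked}),\qquad
b_{e'}:=\max_{R_{e'}}z\quad(e'\text{ unmarked}).
\]
We claim that every term of $\mathcal P$ in $R_{e'}$ satisfies $z\ge b_{e'}$.
For marked $e'$, this follows from (c) applied to $\mathcal P_{e'}$; the one
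term of $\mathcal P$ that was replaced by $\widehat\gamma_{e'}$, if any, has
$z=b_{e'}$. For unmarked $e'$, only the parent of $e'$ can contribute to $z$ on
$R_{e'}$, and the claim holds because $e'$ was left unmarked.

Moreover, $z(\gamma)=b_e+1$. The point $u$ is common to all our presentations,
so it minimizes $z$ on $\Omega$ by (a). Therefore
\[
z(q)\le\min_\Omega z-\sum_{e'}n_{e'}b_{e'}-1 .
\]
On the other hand, the real solution of Step 2 involves no bad roots. By (c)
and the definition of $b_{e'}$, those of its roots that lie in $R_{e'}$ satisfy
$z\le b_{e'}$. Hence $z(q)\ge\min_\Omega z-\sum_{e'}n_{e'}b_{e'}$, a
contradiction. The opposite inclusion in the proposition is obvious.
\end{proof}

\subsection{The case of a PRV triple.}

\begin{thm}\label{thm:prv}
Let $G$ be simply-laced, and let $f\in\Lambda_+^3$ satisfy
$w_1f_1+w_2f_2+w_3f_3=0$ for some $w_a\in W$, with $f_1$ regular. For each
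$p\in\ol\Gamma_3$, there is $k\ge0$ such that $p+kf\in\Gamma_3$.
\end{thm}

\begin{proof}
Let $x\in X$ be the $T$-fixed point given by the extremal vectors of weights
$w_af_a$. The moment map vanishes at $x$. By the Kempf-Ness theorem \cite{KN},
after replacing $f$ by a positive multiple, there is an invariant section
$\sigma$ of $\CL$ with $\sigma(x)\ne0$, and $Gx$ is closed in
$\{\sigma\ne0\}$. So \S\ref{subsec:orbit} applies. The diagonalizable group $S$
contains $T$, and hence equals $T$.

For $a=2,3$, set $\ell_a:=(w_af_a,\cdot)$; then $\Phi_a=\Phi\cap\ker\ell_a$ is
the root system of $L_a$. Since $f_1$ is regular,
$\Phi_2\cap\Phi_3=\emptyset$. By Lemma \ref{lem:dim}, the set $\Sigma$ of
nonzero weights of $\CN$ is as in Proposition \ref{prop:mink}.

Let $\chi_0$ be the weight of the line $E_1(p)$, and set
$\Omega_a:=\wt E_a(p)$. Choose $m\ge1$ with $mp\in\Gamma_3$. Lemma
\ref{lem:crit}, applied to $mp$, gives
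$-\chi_0\in\Pi_2+\Pi_3-\BR_{\ge0}\Sigma$. Since $Z(G)$ acts trivially on
$\CE(p)_x$, we also have $-\chi_0\in\Omega_2+\Omega_3+Q$. By Proposition
\ref{prop:mink}, some weight of $\CE(p)_x$ lies in $\BN\Sigma$. The theorem now
follows from Lemma \ref{lem:crit}.
\end{proof}

\appendix
\section{Appendix: On the choice of the closed orbit.}
\setcounter{subsection}{1}\setcounter{thm}{0}

We keep the notation of \S\ref{subsec:orbit}. Luna's slice theorem \cite{Lu}
provides an $S$-stable, locally closed affine subvariety $Y\ni x$ of $U$, and
an $S$-morphism $Y\to\CN$ sending $x$ to $0$, such that both $G\times^SY\to U$
and $Y\to\CN$ are strongly \'etale. Strongly \'etale morphisms preserve
stabilizers and closedness of orbits. Hence, if the $S$-orbit of $v\in\CN$ is
closed, then its stabilizer $S_v$ is the stabilizer of a point of $U$ with
closed $G$-orbit. (Rescale $v$ so that it lies in the open image of $Y$.)

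\begin{lem}\label{lem:luna}
Among the points of $U$ with closed orbit, choose $x$ so that $\dim S$ is
minimal and, subject to this, $S$ has the fewest connected components. Then
\eqref{eq:pointed} holds.
\end{lem}

\begin{proof}
Suppose that $\sum_{l=1}^rn_l\chi_l=0$, with $r\ge1$, distinct
$\chi_l\in\Sigma$, and positive integers $n_l$. Take nonzero
$v_l\in\CN_{\chi_l}$, and set $v:=\sum_lv_l$. The orbit $Sv$ lies in
\[
\Bigl\{\sum_lt_lv_l\Bigm|\prod_lt_l^{n_l}=1\Bigr\}.
\]
This is a closed subset of $\CN$, and a subgroup of the torus with coordinates
$t_l$. The orbit is the image of a homomorphism from $S$ to this subgroup, so
it is closed. But $S_v=\bigcap_l\ker\chi_l$ is a proper closed subgroup of $S$.
This contradicts the choice of $x$.
\end{proof}

\end{document}
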